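\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\E}{\mathcal E}
\newcommand{\X}{\mathcal X}
\newcommand{\Jac}{\mathcal J}
\newcommand{\D}{\mathsf D}
\newcommand{\Db}{\bar{\mathsf D}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\les}{\lesssim}

\begin{document}

\title[Generic regularity of the harmonic map heat flow]{Generic global regularity for the degree-one harmonic map heat flow to $\mathbb S^2$, without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

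\begin{abstract}
We consider the harmonic map heat flow from $\R^2$ to $\Sp$, with no symmetry assumption. We prove that the initial data which blow up in finite time by shedding a single degree-one bubble form a meagre set, whatever their energy. As a consequence, a generic map of degree one with energy below three times that of the harmonic map has a global smooth solution. In this class, that confirms the prediction that finite-time blow-up is an exceptional event. The proof first bounds the speed of the bubble by its size, using unique continuation in complex time. It then shows that an open set of such solutions would contain bubbles which rotate faster than this bound allows.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Results}

Let $u(\cdot,t):\R^2\to\Sp\subset\R^3$ solve the harmonic map heat flow of Eells and Sampson \cite{ES},
\begin{equation}\label{flow}
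u_t=\Delta u+|\nabla u|^2u,\qquad u(\cdot,0)=u_0 .
\end{equation}
A smooth solution dissipates its energy and keeps its degree, where
\[
\E(u)=\frac12\int_{\R^2}|\nabla u|^2,\qquad \deg u=\frac1{4\pi}\int_{\R^2}u\cdot(u_x\times u_y).
\]
One has $\E(u)\ge4\pi|\deg u|$, with equality precisely for harmonic maps. The harmonic maps $Q$ of degree one are the M\"obius transformations, and $\E(Q)=4\pi$.

The energy is scale invariant, and by Struwe \cite{St} regularity can fail only through the bubbling of harmonic maps. The bubbles account for all the lost energy \cite{Q,DT}. The decomposition has recently been studied continuously in time \cite{JL,JLS}, and \cite{RWW,HLS} give further information on the limit map at a singular time.

Whether singularities actually form is best understood for $m$-corotational maps. Building on \cite{GNT}, Gustafson and Roxanas \cite{GR} proved global regularity for $m\ge4$ and degree $m$, up to three times the energy of the harmonic map. Global regularity at all energies is now known for $m\ge3$ \cite{KM} and for $m=2$ \cite{JK}. Degree one behaves differently. Finite-time blow-up occurs \cite{CDY}, at rates predicted in \cite{BHK} and realized by Rapha\"el and Schweyer \cite{RSa,RSb}, and the slowest rate is \emph{stable} within the corotational class. Bubble trees do not occur in that class \cite{K}.

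This stability is believed to be an artifact of the symmetry. Formal and numerical work of van den Berg and Williams \cite{BW} indicates that a slightly twisted bubble shrinks, turns quickly by $180$ degrees, and expands again, so that blow-up should be non-generic. The same phase appears in the codimension-one blow-up for Schr\"odinger maps \cite{MRR}. Without symmetry, D\'avila, del Pino and Wei \cite{DPW} constructed blow-up solutions of the heat flow which persist on a codimension-one set of data. Such constructions do not say what happens off this set, nor whether some other singular behaviour is stable. We are not aware of an earlier result on generic regularity for \eqref{flow} without symmetry.

We work in the complete metric space
\[
\X:=\{u_0\in C^\infty(\R^2;\Sp)\ :\ \nabla u_0\in H^k\text{ for all }k\},
\]
with the topology given by $\|u-v\|_{L^\infty}+\|\nabla(u-v)\|_{H^k}$, $k\ge0$. We write $T(u_0)$ for the lifespan of the smooth solution. Our main result concerns the open set
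\[
\X_1:=\{u_0\in\X\ :\ \deg u_0=1,\ \E(u_0)<3\,\E(Q)\},
\]
the degree-one counterpart of the class in \cite{GR}, with the symmetry removed.

\begin{theorem}\label{main}
For every $T_0<\infty$, the set $\{u_0\in\X_1:T(u_0)>T_0\}$ is open and dense in $\X_1$. In particular, for a dense $G_\delta$ set of $u_0\in\X_1$ the solution of \eqref{flow} is global and smooth.
\end{theorem}

This follows from a statement valid at all energies and degrees. We say that a solution has a \emph{simple blow-up} if $T(u_0)<\infty$, energy concentrates at exactly one point as $t\nearrow T(u_0)$, and the amount concentrated is $4\pi$.

\begin{theorem}\label{meagre}
The set of $u_0\in\X$ whose solution has a simple blow-up is meagre in $\X$.
\end{theorem}

\noindent{\it Remarks:}
\begin{itemize}
\item The word ``generic'' cannot be dropped, by \cite{RSa}. Up to a reflection, the blow-up solutions of \cite{RSa,RSb} lie in $\X_1$, so each of them is a limit of global smooth solutions.
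\item No rate, nondegeneracy or smallness is assumed, and the perturbation is made at time zero, in the smooth topology.
\item Theorem \ref{meagre} does not cover singular times at which several bubbles, or a bubble of higher degree, form. Generic regularity at all energies therefore remains open. So does the Landau--Lifshitz case, since we use the maximum principle.
\end{itemize}

Here is the idea of the proof. In a stereographic coordinate the bubble is $p(t)/(z-a(t))$. Its scale is $\la=|p|$, and $\arg p$ is its phase. Formally \cite{BHK,DPW}, $\dot p\log(1/\la)$ is proportional to the $\bar\p$-derivative of the surrounding map at the bubble. Blow-up then means that a curve in the plane hits the origin, which should not be typical. The difficulty is that the driving field may vanish at the singular time, a priori to infinite order. The bubble could then oscillate so violently that nothing could be said about the linearized flow.

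Section \ref{sec:simple} excludes this, by proving that $|\dot p|\les|p|/(T-t)$ at every simple blow-up (Proposition \ref{rate}). We repeatedly remove the bubble and solve \eqref{flow} from the resulting map, for \emph{complex} times in a disc centred at $T$. The driving field becomes a holomorphic function which changes little at each removal, and such a function cannot vanish to infinite order. We also use two known mechanisms: the boundedness of $\bar\p u$ near a holomorphic bubble (see \cite{SW}), and a parabolic form of Topping's repulsion \cite{T}.

Section \ref{sec:inst} shows that the linearized flow along such a solution nearly conserves the variation of $p$. If an open set of data blew up in this way, we could move inside it so as to turn the bubble $\log^2(1/\la)$ times at a late time. But the speed bound allows each solution only $O(\log(1/\la))$ turns.

\section{Heat Flow Near a Simple Singularity}\label{sec:simple}

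\subsection{Analytical ingredients}

We use the following standard facts \cite{St,LW}. For $u_0\in\X$ there is a unique maximal solution in $C([0,T);\X)$, and $\int_0^T\|u_t\|_{L^2}^2\,dt\le\E(u_0)$. If $T<\infty$, then $\|\nabla u\|_{L^\infty}$ is unbounded. The lifespan is lower semicontinuous. The solution depends continuously on $u_0$, and smoothly on finitely many parameters of a compactly supported perturbation. For $0\le\psi\le1$,
\begin{equation}\label{locen}
\Big|\frac{d}{dt}\int\psi|\nabla u|^2\Big|\les\|u_t\|_{L^2}^2+\|\nabla\psi\|_{L^\infty}\E(u_0)^{1/2}\|u_t\|_{L^2}.
\end{equation}
There is $\epsilon_0>0$ such that if the energy in a disc of radius $R$ is at most $\epsilon\le\epsilon_0$ during a time $R^2$, then $R^k|\nabla^ku|\les_k\sqrt\epsilon$ on the half-size backward cylinder ($\epsilon$-regularity). Consequently, at a finite $T$ no energy escapes to infinity, and $\nabla u$ stays bounded in every $H^k$ away from the concentration points.

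Write $z=x+iy$. Let $P^u$ be the projection onto $T_u\Sp$, let $D_j=P^u\p_j$ and $J=u\times{}$, and set
\[
\D=D_x-JD_y,\quad \Db=D_x+JD_y,\quad \eta=u_x+Ju_y,\quad \Jac=u\cdot(u_x\times u_y).
\]
Repeated indices $j\in\{x,y\}$ are summed. We have
\begin{equation}\label{alg}
|\eta|^2=|\nabla u|^2-2\Jac,\qquad|\nabla u|^2u=2u_x\times u_y+|\eta|^2u .
\end{equation}
Since $[D_x,D_y]=-\Jac J$, a solution of \eqref{flow} satisfies
\begin{equation}\label{etaeq}
u_t=\D\eta,\qquad(D_t-D_jD_j+\Jac)\eta=0 .
\end{equation}
For any $\R^3$-valued function $Y$, direct differentiation gives
\begin{equation}\label{Sdef}
\begin{split}
(D_t-D_jD_j+\Jac)P^uY=\mathcal S_u[Y]:={}&P^u(Y_t-\Delta Y)+2(u\cdot\p_jY)\p_ju\\
&+(\p_ju\cdot Y)\p_ju+\Jac P^uY .
\end{split}
\end{equation}

Fix a finite $10^{-4}$-dense set $\mathcal P\subset\Sp$. For $N\in\mathcal P$, let $w$ be the stereographic coordinate which vanishes at $N$ and in which $J$ is multiplication by $i$. We also write $w$ for $w\circ u$. In this coordinate a tangent vector $\xi\in\C$ has length $2|\xi|/(1+|w|^2)$, the field $\eta$ is $2w_{\bar z}$, and
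\begin{equation}\label{chart}
D_j\xi=\p_j\xi-\frac{2\bar w\,\p_jw}{1+|w|^2}\xi,\qquad w_t=4w_{z\bar z}-\frac{8\bar w}{1+|w|^2}w_zw_{\bar z}.
\end{equation}
Finally, $\chi$ is a smooth cut-off equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$, and $\pi(Y)=Y/|Y|$.

\subsection{Bubbling description}

For the rest of this section $u$ has a simple blow-up, translated to the point $z=0$, $t=0$. Thus $t<0$, and all times considered are close to $0$. Constants may depend on $u$.

\begin{lemma}\label{bubble}
After possibly reflecting the target, there are $N\in\mathcal P$, $r_0>0$ and smooth complex functions $a(t),p(t)$ with the following properties, where $\la=|p|$ and $r=|z-a|$.
\begin{enumerate}
\item $u(a,t)=-N$ and $\p_z(1/w)(a,t)=1/p$. For $r\le r_0$, $u$ is within $1/100$ of the map with coordinate $p/(z-a)$. As $t\to0$, $u(a+\la z,t)$ differs by $o(1)$ in $C^1_{loc}$ from the map with coordinate $w_*+p/(\la z)$, for a constant $w_*$.
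\item $|\eta|\les1$, $\ \la+|a|\les|t|$, $\ |\nabla^ku|\les_k\min(1,r+\la)^{-k}$, and
\begin{equation}\label{grad}
|\nabla u|\les\frac{\la}{(r+\la)^2}+\log\Big(2+\frac1{r+\la}\Big).
\end{equation}
\item Let $\mathcal C(z,t)$ be the backward parabolic cylinder of radius $c\min(1,r+\la)$ at $(z,t)$. Then
\[
\min(1,r+\la)|\nabla\eta|\les\sup_{\mathcal C(z,t)}|\eta|,\qquad|\dot a|+|\dot p|\les\sup_{\mathcal C(a,t)}|\eta| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{locen}, the energy localized at scale $R$ changes by $o(1)$ over times $O(R^2)$, as $R,t\to0$. Let $B_{\rho(t)}(a_0(t))$ be a smallest disc containing energy $\epsilon_0/2$. Then $\rho,a_0\to0$. By $\epsilon$-regularity, along any sequence of times tending to $0$, a subsequence of the solutions rescaled to this disc converges smoothly on backward cylinders to a nonconstant harmonic map. This map has energy at most $4\pi$. So it has degree $\pm1$ and carries all of the concentrated energy.

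The energy in the \emph{neck} $R\rho\le|z-a_0|\le r_0$ is therefore as small as we like if $R$ is large, $r_0$ is small and $t$ is close to $0$. By $\epsilon$-regularity, so is $|z-a_0||\nabla u|$. We also obtain the bounds on $\nabla^ku$, with $(a_0,\rho)$ in place of $(a,\la)$, on the corresponding backward cylinders. The sign of the degree cannot change, because $\int_{B_{r_0}}\Jac$ is continuous in $t$. We reflect to make it positive.

Now $\sup_t\|\eta\|_{L^2(B_{r_0})}$ is small. By \eqref{alg}, \eqref{etaeq} and Kato's inequality, $(\p_t-\Delta)|\eta|\le\frac12|\eta|^3$. If $|\eta|$ were unbounded near $(0,0)$, point-picking would give a cylinder of radius $1/M$ on which $|\eta|\le2M$, with $|\eta|=M$ at its top centre. The mean value inequality would then give $M\les M\sup_t\|\eta\|_{L^2(B_{r_0})}$, which is false. So $|\eta|\les1$.

On a sub-annulus of the neck where $|w|\le1$ in some coordinate, the mean of $w$ over circles has radial derivative equal to the mean of $2e^{-i\vartheta}w_{\bar z}$, which is bounded. The oscillation on each circle is small. By continuity in the outer radius, the oscillation of $u$ over the whole neck is small. Hence $u(\cdot,0)$ is continuous at $0$, and $u(0,0)$ is the value of the bubble at infinity. Choose $N\in\mathcal P$ closest to this value. The implicit function theorem gives $a$ and $p$ as in (1), with $\la\approx\rho$ and $|a-a_0|\les\rho$.

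Interior estimates for the linear system \eqref{etaeq} bound the derivatives of $\eta$, and so of $u_t=\D\eta$. Differentiating the equations defining $a$ and $p$ then gives (3). In particular $|\dot a|+|\dot p|\les1$, so $\la+|a|\les|t|$.

Finally, apply the Cauchy--Pompeiu formula on $R\la\le r\le r_0$, where $|w|\le1$ and $w_{\bar z}$ is bounded. The inner boundary integral is $O(\la/r)$, and the other two terms are log-Lipschitz. So the oscillation of $w$ on a disc of radius $r/4$ at distance $r$ from $a$ is $\les\la/r+r\log(1/r)$. Since $|\nabla w_{\bar z}|\les1/r$, the interior estimate for $\p_{\bar z}$ gives \eqref{grad}.
\end{proof}

We set $\La(t)=\sup_{t\le t'<0}\big(\la(t')+|a(t')|\big)$, so that $0<\La(t)\les|t|$.

\subsection{Regular solutions in complex time}

Call a smooth map $v:\R^2\to\Sp$ \emph{regular at time} $t$ if $\E(v)\le\E(u_0)+1$ and
\[
\mathcal R_t(v):=\sum_{k=2}^6|t|^{(k-1)/2}\|\nabla^kv\|_{L^2}\le|t|^{1/4}.
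\]
We denote by $v$ also the solution of \eqref{flow} starting from it, and put $V=v_x+v\times v_y$.

\begin{lemma}\label{complex}
Let $v$ be regular at a time $t_0$ close to $0$.
\begin{enumerate}
\item For $t_0\le t<0$ we have $\mathcal R_t(v(t))\le(t/t_0)^{2/5}\mathcal R_{t_0}(v(t_0))$, and $|\nabla^kv|\les|t|^{1/8-k/2}$ for $1\le k\le4$.
\item $g(t):=V(0,t)$ is a power series $\sum_kg_kt^k$ on $|t|<|t_0|$, and $|g_k|\le|t_0|^{-k-1/2}$.
\item Let $v'$ also be regular at $t_0$. Suppose that $K\ge1$ and that, at time $t_0$, $\|\nabla^k(v-v')\|_{L^2}\le X(K/|t_0|)^{k/2}$ for $0\le k\le3$. Then for all $k\ge0$,
\[
|g_k-g'_k|\les\sqrt K\,X\,|t_0|^{-k-1}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The Moser product estimates give $\|\nabla^{k-1}(|\nabla v|^2v)\|_{L^2}\les\|\nabla v\|_{L^\infty}\|\nabla^kv\|_{L^2}$. Hence $\frac d{dt}\log\|\nabla^kv\|_{L^2}\les\|\nabla v\|_{L^\infty}^2\les\mathcal R_t/|t|$. Then (1) follows by continuity and interpolation.

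Rescale to $t_0=-1$. On the disc $|\zeta|<1$ put $\sigma=\operatorname{Re}(\zeta+1)$, so that $\sigma\ge|\zeta+1|^2/2$. Let $v_0=v(-1)$, and look for $v=v_0+f$ with
\[
f(\zeta)=\int_{-1}^\zeta e^{(\zeta-\zeta')\Delta}\big[\Delta v_0+(\p_jv\cdot\p_jv)v\big](\zeta')\,d\zeta' .
\]
Here the integral is along a segment, and the dot product is complex bilinear. The semigroup maps $H^3$ to $H^4$ with norm $\les(\operatorname{Re}(\zeta-\zeta'))^{-1/2}$. The integral of this along the segment is $2|\zeta+1|\sigma^{-1/2}\les1$. Since $\nabla^2v_0$ is small in $H^4$ and $\nabla v_0$ is small in $W^{3,\infty}$, the right side is a contraction on a small ball of bounded holomorphic $H^4$-valued functions on the disc. So $g$ is holomorphic and small there, which gives (2).

For (3), $\xi=v-v'$ solves a linear heat equation with first- and zeroth-order terms. On the ray $\arg(\zeta+1)=\vartheta$ we have $\sigma\le2\cos^2\vartheta$. For $s=0,\dots,3$, the energy estimate along the ray is
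\[
\frac d{d\sigma}\|\xi\|_{H^s}^2\le-\|\xi\|_{H^{s+1}}^2+\frac{C}{\cos^2\vartheta}\|\xi\|_{H^s}^2 .
\]
Therefore $\|\xi\|_{H^s}\les X\min(K,1/\sigma)^{s/2}$, and
\[
|g-g'|\les\|\xi\|_{H^1}^{1/2}\|\xi\|_{H^3}^{1/2}\les\frac X{\sigma+1/K}.
\]
At $\zeta=-\rho e^{i\varphi}$ with $\rho<1$ and $|\varphi|\le\pi$, we have $\sigma\gtrsim\varphi^2$. So the mean of $|g-g'|$ on each circle is $\les\sqrt KX$, and Cauchy's formula finishes the proof.
\end{proof}

\subsection{Approximate solutions}\label{sec:approx}

For a large integer $K$ and a starting time $t_0$, put
\[
t_j=t_0e^{-j/K},\qquad h_j=t_{j+1}-t_j\approx|t_j|/K,\qquad\La_j=\La(t_j).
\]
Unless we say that $K$ is fixed, constants do not depend on $K$, and neither does the required smallness of $|t_0|$. Let $\delta>0$ be the small constant chosen in Lemma \ref{outer}. A pair $(v,E)$ is \emph{admissible at} $t_j$ if $v$ is regular at time $t_j$, and
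\begin{equation}\label{adm}
\begin{gathered}
v=u(t_j)\ \text{ for }|z|\ge\delta\sqrt{h_j},\qquad|u(t_j)-v|\le E/|z|,\\
X:=E+\La_j\le K^{-5}|t_j|^{4/5}.
\end{gathered}
\end{equation}

Given such a pair, we compare the solutions $u$ and $v$ on $[t_j,t_{j+2}]$. Translate time and rescale parabolically so that $[t_j,t_{j+1}]$ becomes $[0,1]$, and $[t_j,t_{j+2}]$ becomes $[0,b]$ with $b\le2$. The quantities $E$, $\La=\La_j$ and $X$ scale as lengths. With $\e=C|t_j|^{1/8}$, in these units we have
\begin{equation}\label{win}
\begin{gathered}
X,\ |\eta|,\ |\dot a|+|\dot p|\le\e,\qquad|\nabla^kv|\le\e\quad(1\le k\le4),\\
|\nabla u|\le\frac{C\la}{(r+\la)^2}+\e\Big(1+\log_+\frac1{r+\la}\Big).
\end{gathered}
\end{equation}
Let $e=u-v$ and $\omega(z)=|z|^{-1}(1+|z|)^{-1}$.

\begin{lemma}\label{outer}
If $\delta$ and $\e$ are small, then on $[0,b]$
\[
|e|\les X\omega,\qquad|\nabla e|\les X|z|^{-2}+X\omega\,t^{-1/2}\quad(|z|\ge4\La),
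\]
and $|e(\cdot,1)|\le(C\La+E/200)\,\omega$.
\end{lemma}

\begin{proof}
Let $X'=\max(\La,\sup|e|/\omega)$. This is finite, since $e$ solves a linear parabolic system with bounded coefficients and initially has compact support. Interior estimates give the gradient bound with $X'$ in place of $X$.

Put $Z=\eta-V=e_x+u\times e_y+e\times v_y$. By \eqref{alg},
\[
e_t-\Delta e=\p_x\big(e\times(u+v)_y\big)-\p_y\big(e\times(u+v)_x\big)+2(Z\cdot V)u+|V|^2e+|Z|^2u .
\]
Moving the derivatives off $e$ in $(Z\cdot V)u$, the right side becomes
\[
\operatorname{div}F+F_0+|Z|^2u,\qquad|F|+|F_0|\les|e|(|\nabla u|+\e).
\]
Since $|Z|\les\e$, the gradient bound gives $|Z|^2\les\min(\e^2,X'^2|z|^{-4})+\e X'\omega\,t^{-1/2}$.

Suppose that a function $S$ satisfies, at all times,
\begin{equation}\label{class}
\|S\|_{L^1(B_1)}\le m,\qquad|S|\le m|z|^{-2}\quad\text{for }|z|\ge2\La .
\end{equation}
Then $|\int_0^t\nabla^ke^{(t-s)\Delta}S\,ds|\les m\,\omega$ for $|z|\ge4\La$ and $k=0,1$. To see this, split the convolution at radius $|z|/2$, and use that the heat kernel $G_s$ satisfies $\int_0^2\sup_{|z'|\ge\rho}(G_s+|\nabla G_s|)(z')\,ds\les\rho^{-1}e^{-\rho}$.

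By \eqref{win} and $|e|\le\min(2,X'\omega)$, the functions $F$, $F_0$ and $\min(\e^2,X'^2|z|^{-4})$ satisfy \eqref{class} with
\[
m\les\La\log(2+X'/\La)+\e X'.
\]
Also $e^{t\Delta}\omega\les\omega$, which handles the rest of $|Z|^2$. For $|z|\le4\La$ we simply have $|e|\les\La\omega$. Duhamel's formula now gives
\[
|e|\le|e^{t\Delta}e(0)|+C\big(\La\log(2+X'/\La)+\e X'\big)\omega .
\]
The first term is $\les E\omega$, so $X'\les E+\La$. At $t=1$ the first term is $\les\delta E\omega$, because $\|e(0)\|_{L^1}\le2\pi\delta E$. This gives the last claim.
\end{proof}

In particular, for $t\ge\frac14$ and $|z|\le2$,
\begin{equation}\label{ebounds}
|e|\les\frac X{r+X},\qquad|\nabla e|\les\frac X{r(r+X)},\qquad|\eta-V|\les\frac X{|z|^2}.
\end{equation}

At the rescaled time $1$ we remove the bubble again, setting
\[
v'=\pi\big(v+(1-\chi(2|z|/\delta))\,e\big).
\]
Then $v'=u$ for $|z|\ge\delta/2$, and $|u-v'|\le2|e|$. By interior estimates, $\|v'-v\|_{H^6}\les X$. In the original units this changes $\mathcal R_{t_{j+1}}$ by at most $CK^3X|t_j|^{-1/2}\les K^{-2}|t_j|^{3/10}$. This is less than the margin $c|t_j|^{1/4}/K$ left by Lemma \ref{complex}(1). The energy of $v'$ in $|z|\le\delta/2$ is small. So $v'$ is regular at $t_{j+1}$.

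Thus an admissible pair $(v_0,E_0)$ generates a sequence $(v_j,E_j)$, with $X_j=E_j+\La_j$, which continues for as long as the last condition in \eqref{adm} holds. In the original units, with $g_j(t)=V_j(0,t)=\sum_kg_{j,k}t^k$, Lemmas \ref{outer} and \ref{complex} give
\begin{align}
E_{j+1}&\le C\La_j+E_j/100,\label{R1}\\
|g_{j+1,k}-g_{j,k}|&\les\sqrt K\,X_j|t_{j+1}|^{-k-1},\qquad|g_{0,k}|\le|t_0|^{-k-1/2}.\label{R3}
\end{align}
Since the cut was made at radius $\delta/2$, each new pair also satisfies the first condition of \eqref{adm} for the partition with $2K$ in place of $K$.

For fixed $K$, an infinite sequence can be started at any $t_0$ close enough to $0$. Indeed, use $\chi$ and $\pi$ to interpolate, at radius $\delta\sqrt{h_0}$, between $u(t_0)$ and one of its values on that circle. By \eqref{grad} and interior estimates, $|\nabla^ku(t_0)|\les|z|^{1-k}\log(1/|t_0|)$ for $\delta\sqrt{h_0}/2\le|z|\le1$. So the resulting map is regular, and $E_0\les|t_0|\log(1/|t_0|)$. Then \eqref{R1} gives
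\begin{equation}\label{Xcrude}
X_j\les|t_j|\log(1/|t_0|)\quad\text{for all }j.
\end{equation}

\subsection{Modulation argument}

We return to the rescaled interval $[0,b]$, and set
\[
A=\sup_{1/4\le t\le b}|V(0,t)|,\qquad L=\log(1/X),\qquad B=A+X+\e XL,\qquad\mu=B/L .
\]
The point of the next lemma is that only the \emph{value} of $V$ at the origin drives the bubble. The derivatives of $V$, which may be far larger, enter only when multiplied by $X$.

\begin{lemma}\label{core}
For $t\ge\frac12$ and $|z|\le\frac32$, we have $|\eta-P^uV|\les B$. For $t\ge\frac34$,
\begin{equation}\label{etacore}
|\eta|\les\mu\log(2+r/\la)+\e r .
\end{equation}
Consequently $|\dot a|+|\dot p|\les\mu$ for $t\ge1$.
\end{lemma}

\begin{proof}
By \eqref{etaeq} and \eqref{Sdef}, for any $Y$ the function $f=|\eta-P^uY|$ satisfies
\begin{equation}\label{kato}
(\p_t-\Delta+\tfrac12|\nabla u|^2)f\le\e^2f+|\mathcal S_u[Y]| .
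\end{equation}

First take $Y=V$, on $|z|\le2$, $t\ge\frac14$. Subtract $\mathcal S_v[V]=0$ and use $v\cdot\p_jV=-\p_jv\cdot V$. This gives
\[
|\mathcal S_u[V]|\les|V||\nabla e|(|\nabla e|+\e)+\e|e|(|\nabla e|+1).
\]
Since $|V|\les B+\e r$, \eqref{ebounds} yields
\[
|\mathcal S_u[V]|\le CB(|\nabla u|^2+1)+S,\qquad S=C\e\Big(\frac{X^2}{r(r+X)^2}+\frac X{r+X}\Big)1_{|z|\le2}.
\]
We have $\|S\|_{L^1}\les\e X$ and $S\les\e/r$, so $\|e^{s\Delta}S\|_{L^\infty}\les\e\min(X/s,s^{-1/2})$. Hence the heat potential $\Psi$ of $S$ satisfies $\Psi\les\e XL$.

For $C_1$ large, $\beta=\Psi+C_1Be^t$ is a supersolution of \eqref{kato}. So $(f-\beta)_+$ is a subsolution of $\p_t-\Delta-\e^2$. Apply the local boundedness estimate for subsolutions with exponent $\frac12$ \cite{Li}. Since $f\les X/|z|^2$ by \eqref{ebounds}, it gives $(f-\beta)_+\les X$. This proves the first claim.

The first claim gives \eqref{etacore} for $\la^{2/3}\le r\le1$, where $\log(r/\la)\ge L/3$. For $r\ge1$, \eqref{etacore} follows from $|\eta|\le\e$.

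For $r\le\la^{2/3}$, fix a time $t_1\ge\frac34$ and freeze $a$, $\la$ and $r$ at that time. Work in the cylinder $r\le\la^{2/3}$, $t_1-\la\le t\le t_1$. There the true parameters differ from the frozen ones by at most $\e\la$. So $|\nabla u|\les\la(r+\la)^{-2}$ in the cylinder, and $\frac12|\nabla u|^2\ge c\la^{-2}$ for $r\le\la$.

Take $Y=(z-a)\cdot\nabla V(a,t_1)$, the linear part of $V$. Then $|Y|\les\e r$ and $|V-Y|\les B$, so $f\les B$. Also $|u\cdot\p_jY|\les\e(|e|+r+\la+B)$. The right side of \eqref{kato} is therefore bounded by
\[
S(r)=C\frac{\e\la^2}{(r+\la)^3}+C\e\Big(\frac X{r+X}+r+B\Big)\frac{\la}{(r+\la)^2}+CB .
\]
On this disc $\|S\|_{L^1}\les\e X+B/L\les\mu$, and $S\les\mu/\la^2$. Hence the radial solution of $\Delta\Psi=S$ with $\Psi(0)=0$ satisfies $0\le\Psi\les\mu\log(2+r/\la)$.

Let $b_0(\rho)\approx\log(2+\rho)$ be the radial solution of $\Delta b_0=\frac c21_{B_1}b_0$ with $b_0(0)=1$. For $C_1$ large, $\beta=C_1\mu\,b_0(r/\la)-\Psi$ is at least $\frac12C_1\mu\,b_0(r/\la)$. It follows that $(-\Delta+\frac12|\nabla u|^2)\beta\ge S$, and that $\beta\ge f$ on the lateral boundary. Thus $(f-\beta)_+$ is subcaloric and vanishes on the lateral boundary. At time $t_1$ it is $\les B\exp(-c\la^{-1/3})\les\mu$. This proves \eqref{etacore}. The last claim follows from Lemma \ref{bubble}(3).
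\end{proof}

We also need to know that a nonzero field does move the bubble.

\begin{lemma}\label{law}
Fix $K$. Let $q^v$ be the $\bar z$-derivative of the coordinate $w^v$ of $v$. As $t_j\to0$, uniformly for $1\le t'\le t''\le b$,
\[
\Big[p\log\frac1\la\Big]_{t'}^{t''}=2\int_{t'}^{t''}q^v(0,t)\,dt+o(A+XL).
\]
\end{lemma}

\begin{proof}
Let $R=R_0\la(t)$, with $R_0$ a large constant. On $R/2\le r\le1$ we have $|w|,|w^v|\le1$. Put $d=w-w^v$ and $q=d_{\bar z}$. By Lemma \ref{core} and \eqref{ebounds}, $|q|\les\min(B,X/r^2)$. Define
\[
M(t)=\int d\,\Theta\,dxdy,\qquad\Theta=\frac{\chi(r)-\chi(r/R)}{\bar z-\bar a}.
\]

We first evaluate $M$. With $m(\rho)=\frac1{2\pi i}\oint_{r=\rho}d\,dz$, we have
\[
M=2\pi\int m(\rho)\big(\chi(\rho)-\chi(\rho/R)\big)\frac{d\rho}\rho .
\]
Lemma \ref{bubble}(1) gives $m(R/2)=p+o(\la)$. By Stokes' theorem, $m(\rho)-m(R/2)$ is $\frac1\pi$ times the integral of $q$ over the annulus in between. For any $\kappa>0$, $\int|q|\log(1/r)\le\kappa B+C_\kappa X$. Since $\la\log(1/\la)\le XL$, we get
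\[
M=2\pi p\log(1/\la)+o(A+XL).
\]

Next we differentiate $M$. By \eqref{chart}, $d_t=4q_z+\mathcal N$, where
\[
|\mathcal N|\les|\nabla w||q|+(|\nabla d|+\e|d|)(B+\e r).
\]
By \eqref{win} and \eqref{ebounds}, $\int|\mathcal N||\Theta|\les(R_0^{-1}+\e)B+\e XL$.

Since $\p_z\Theta=\big(\chi'(r)-R^{-1}\chi'(r/R)\big)/(2r)$, we have
\[
\int4q_z\Theta=4\pi\big(\langle q\rangle_1-\langle q\rangle_R\big),
\]
where the brackets are averages over $r\approx1$ and $r\approx R$. Here $\langle q\rangle_1=O(X)$. By \eqref{etacore}, $\langle q\rangle_R=-q^v(0,t)+O_{R_0}(\mu)$.

Finally, $\int d\,\p_t\Theta=O_{R_0}(|\dot a|+|\dot p|)=O_{R_0}(\mu)$. For the term with $\dot a$, integrate by parts and use $\int|\nabla d||\Theta|\les1$. The term with $\dot\la$ is supported in $r\approx R$, where $|d|\les1$.

Since $B\le A+XL$ and $\mu+X=o(A+XL)$, the lemma follows by taking $R_0$ large.
\end{proof}

We record these results in the original units. Let $\e_j=C|t_j|^{1/8}$ and $L_j=\log(\sqrt{h_j}/X_j)$, and let $A_j$ be the supremum of $|g_j|$ on $I_j=[t_j+h_j/4,t_{j+2}]$. Lemma \ref{core} gives
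\begin{equation}\label{R2}
\La_{j+1}-\La_{j+2}\les h_j\mu_j:=\frac{h_jA_j+X_j}{L_j}+\e_jX_j .
\end{equation}
For fixed $K$, we have $v_j(0,t)\to u(0,0)$ on $I_j$ as $j\to\infty$. Let $\ell:\R^3\to\C$ be the projection onto $T_{u(0,0)}\Sp$, followed by the differential of $w$. Then $|\ell g_j(t)|\approx|g_j(t)|$ on $I_j$. Put $\mathfrak m(t)=p\log(\sqrt{|t|}/\la)$. Lemma \ref{law} says that for $t',t''\in[t_{j+1},t_{j+2}]$,
\begin{equation}\label{R4}
\mathfrak m(t'')-\mathfrak m(t')=\int_{t'}^{t''}\ell g_j(t)\,dt+o(h_jA_j+X_jL_j).
\end{equation}

\subsection{No collapse of infinite order}

Summing \eqref{R3} over the past, we always have
\begin{equation}\label{past}
|g_{j,k}|\le|t_0|^{-k-1/2}+C\sqrt K\sum_{i<j}X_i|t_{i+1}|^{-k-1}.
\end{equation}
For small $k$ we can instead sum over the future.

\begin{lemma}\label{jets}
Fix $K$ and an infinite sequence with $X_j=O(|t_j|^\kappa)$. For every $k$ with $k+1<\kappa$, we have $g_{j,k}\to0$ as $j\to\infty$. Hence
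\begin{equation}\label{future}
|g_{j,k}|\le C\sqrt K\sum_{i\ge j}X_i|t_{i+1}|^{-k-1}.
\end{equation}
\end{lemma}

\begin{proof}
The limits exist by \eqref{R3}. Suppose that $k<\kappa-1$ is the first index with a nonzero limit $G$. Decreasing $\kappa$, we may assume $\kappa<k+2$. On $I_j$ we have $|t|\le e^{-c/K}|t_j|$. So \eqref{future} for the lower indices and \eqref{past} for the higher ones give $g_j(t)=Gt^k+o(|t_j|^k)$ there. By \eqref{R4},
\[
|\mathfrak m(t_{j+2})-\mathfrak m(t_{j+1})|\gtrsim|t_j|^{k+1}.
\]
This contradicts $\mathfrak m(t)=O(|t|^\kappa\log(1/|t|))$.
\end{proof}

\begin{proposition}\label{noflat}
There is an $n$ for which $\La(t)$ is not $O(|t|^n)$.
\end{proposition}

\begin{proof}
Suppose not. Put $\theta_K=\exp(-3K^{2/3})$. Let $P(K,t_0)$ be the following statement: there is an admissible pair at $t_0$ with $E_0\le\theta_K|t_0|$, and $\La(t)\le\theta_K|t|$ for all $t\ge t_0$. By \eqref{R1}, any infinite sequence has $X_j=O(|t_j|^{2K})$. So for each large $K$, $P(K,t_0)$ holds for some $t_0$ as close to $0$ as we wish.

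Assume $P(K,t_0)$, with $K$ large and $|t_0|$ small. By \eqref{R1}, $X_j\les\theta_K|t_j|$. Thus the sequence is infinite, and $L_j\ge K^{2/3}$ for all $j$. Put
\[
\gamma=K+\tfrac12,\qquad\mathcal M=\sup_jX_j(t_0/t_j)^\gamma<\infty .
\]
Use \eqref{future} for $k<K$ and \eqref{past} for $k\ge K$. Summing geometric series,
\[
|g_{j,k}||t_j|^{k+1}\les\Big[1+\sqrt K\mathcal M\Big(1+\frac K{|k+1-\gamma|}\Big)\Big](t_j/t_0)^\gamma .
\]
Multiply by $K^{-1}e^{-ck/K}$ and sum over $k$. This gives
\[
h_jA_j\les\big(1+\sqrt K\log K\,\mathcal M\big)(t_j/t_0)^\gamma .
\]
Now $(t_{j+1}/t_j)^\gamma\in[e^{-2},e^{-1}]$ and $\La_j\to0$. Summing \eqref{R2} over the future, and then \eqref{R1} over the past, we find
\[
\mathcal M\les1+\big(K^{-1/6}\log K+\e_0\big)\mathcal M .
\]
Hence $\mathcal M\les1$, and $X_j\les e^{-j}$, with a constant independent of $K$.

Write $\tau_0=\log(1/|t_0|)$. It follows that $P(2K,t_{j_1})$ holds for $j_1=\lceil2\tau_0+CK^{2/3}\rceil$. The new value of $\tau_0$ is at most
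\[
\tau_0(1+2/K)+CK^{-1/3}.
\]
Iterating with $K,2K,4K,\dots$, these values stay bounded. So the starting times stay below some $t_\infty<0$, and $\La(t_\infty)\le\theta_{2^nK}$ for every $n$. This is impossible, because $\La>0$.
\end{proof}

\subsection{The speed of the bubble}

\begin{proposition}\label{rate}
There is an integer $\nu\ge1$ such that $\la(t)=|t|^{\nu+o(1)}$. Moreover,
\[
|\dot a|+|\dot p|\les\frac\la{|t|},\qquad|\eta|+\min(1,r+\la)|\nabla\eta|\les\frac\la{|t|}\log\Big(2+\frac r\la\Big)+|t|^{-7/8}r .
\]
\end{proposition}

\begin{proof}
Let $\nu=\liminf_{t\to0}\log\La(t)/\log|t|$. By Lemma \ref{bubble} and Proposition \ref{noflat}, $1\le\nu<\infty$. Fix a large $K\ge2\nu$ and an infinite sequence, and put $\tau_j=\log(1/|t_j|)$. By \eqref{R1}, $X_j=O(|t_j|^\kappa)$ for every $\kappa<\nu$, and for no $\kappa>\nu$. By \eqref{Xcrude}, $L_j\gtrsim\tau_j$.

Choose $\sigma\in(0,\frac14]$ so that no integer other than possibly $\nu$ lies within $2\sigma$ of $\nu$. Define the envelope
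\[
x_j=X_j|t_j|^{-\nu},\qquad y_j=\sup_i\,x_ie^{-\sigma|\tau_i-\tau_j|}.
\]
The supremum is attained at some index $i(j)$, and $y_i\le e^{\sigma|\tau_i-\tau_j|}y_j$ for all $i,j$. Since $x_ie^{\sigma\tau_i}$ is unbounded, $y_je^{\sigma\tau_j}\to\infty$ and $i(j)\to\infty$.

Put $G_j=g_{j,\nu-1}$ if $\nu$ is an integer, and $G_j=0$ otherwise. Use \eqref{future} for $k+1<\nu$, \eqref{past} for $k+1>\nu$, and \eqref{R3} for $k+1=\nu$. We obtain
\begin{equation}\label{mono}
g_j(t)=G_jt^{\nu-1}+O(y_j|t_j|^{\nu-1})\ \text{ on }I_j,\qquad|G_{j+1}-G_j|\les y_j .
\end{equation}
Insert this in \eqref{R2} and sum over the future, and then sum \eqref{R1} over the past. This gives
\[
x_j\les\sum_ie^{-|\tau_i-\tau_j|}\Big(\frac{|G_i|}{\tau_i}+o(y_i)\Big)+o(y_j)\les\frac{|G_j|}{\tau_j}+o(y_j).
\]

At $i=i(j)$ we have $y_i=x_i$. So for $j$ large, $y_i\les|G_i|/\tau_i$. In particular $G_i\ne0$, and $\nu$ is an integer. For $k$ between $i$ and $j$, we have $y_k=y_ie^{-\sigma|\tau_k-\tau_i|}$. By \eqref{mono}, $|G_j-G_i|\le Cy_i\le\frac12|G_i|$. Therefore, for all large $j$,
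\[
y_j\les|G_j|/\tau_j,\qquad|G_{j+1}-G_j|\les|G_j|/\tau_j,\qquad|G_j|=e^{o(\tau_j)}.
\]

It follows that $h_jA_j+X_jL_j\les|G_j||t_j|^\nu$. Sum \eqref{R4} from $t\in[t_{j+1},t_{j+2}]$ up to time $0$, where $\mathfrak m$ vanishes. We find $|\mathfrak m(t)|\approx|G_j||t|^\nu$, and hence
\[
\la(t)\approx|G_j||t|^\nu/\tau_j\gtrsim h_j\mu_j .
\]
This gives the rate, and $\mu_j\les\la/|t|$. Lemma \ref{core} then gives the bounds on $\dot a$, $\dot p$ and $\eta$. The bound on $\nabla\eta$ follows from Lemma \ref{bubble}(3): for $r\le\sqrt{|t|}$ both $\la$ and $|t|$ are essentially constant on $\mathcal C(z,t)$, and for larger $r$ it suffices that $\eta$ is bounded.
\end{proof}

\section{Instability of Simple Singularities}\label{sec:inst}

\subsection{Tame solutions}

We return to the original time variable, and write $s=T-t$.

\begin{definition}
Let $n\ge2$ and $N\in\mathcal P$. We say that $u_0\in\mathcal F_{n,N}$, and that its solution is \emph{tame}, if the following hold. First, $\E(u_0)\le n$, $\frac1n\le T\le n$, and $\|\nabla u(t)\|_{L^\infty}\le ns^{-n}$ on $[0,T)$. Second, for $0<s<\frac1n$ there are locally Lipschitz functions $a(t),p(t)$ such that, with $\la=|p|$ and $r=|z-a|$:
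\begin{enumerate}
\item $s^n\le\la\le ns$ and $|\dot a|+|\dot p|\le n\la/s$;
\item $u(a,t)=-N$ and $\p_z(1/w)(a,t)=1/p$, and for $r\le\frac1n$ the map $u$ is within $1/100$ of the map with coordinate $p/(z-a)$;
\item $|\nabla u|\le n\la(r+\la)^{-2}+n\log(2+\frac1{r+\la})$;
\item $|\eta|+\min(1,r+\la)|\nabla\eta|\le n\min\{1,\ \frac\la s\log(2+\frac r\la)+s^{-7/8}r\}$.
\end{enumerate}
\end{definition}

By Lemma \ref{bubble} and Proposition \ref{rate}, every solution with a simple blow-up is tame for some $n$ and $N$, up to a fixed reflection of the target.

\begin{lemma}\label{closed}
$\mathcal F_{n,N}$ is closed in $\X$, and $T$ is continuous on it.
\end{lemma}

\begin{proof}
Let $u_{0,k}\in\mathcal F_{n,N}$ converge to $u_0$, and pass to a subsequence with $T(u_{0,k})\to T'$. The gradient bound shows that $T(u_0)\ge T'$, and the solutions converge on compact subsets of $[0,T')$. The points $a_k(t)$ are bounded, since $|\nabla u_k|\gtrsim1$ there. By (1) and the Arzel\`a--Ascoli theorem, a subsequence of $(a_k,p_k)$ converges, and all the conditions pass to the limit. As $\la\to0$ when $t\to T'$, we get $T(u_0)=T'$.
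\end{proof}

From now on we fix $n$ and $N$. Constants may depend on $n$, and $o(1)$ refers to $s\to0$, uniformly over tame solutions.

By (3), (4) and elliptic estimates, the maps $u(a+\la z,t)$ are precompact in $C^1_{loc}$ as $s\to0$. Their limits are holomorphic and have finite energy, and by (2) they have degree one. Thus
\begin{equation}\label{tamecore}
u(a+\la z,t)\ \text{ is $o(1)$-close in $C^1_{loc}$ to a map with coordinate }w_*+p/(\la z),
\end{equation}
with $w_*$ small. For small $s$, it follows that $a$ is the only point where $u=-N$ and $|\nabla u|\ge s^{-1/2}$. By the implicit function theorem, $a$ and $p$ depend smoothly on $t$ and on the parameters of a smooth tame family.

\subsection{Linearized evolution estimates}

Since $\D\Db=D_jD_j+\Jac$, the linearization of \eqref{flow} on tangent fields is
\begin{equation}\label{lin}
D_t\xi=\D\Db\xi+\mathcal W\xi,\qquad\mathcal W\xi=(|\nabla u|^2-\Jac)\xi-(\xi\cdot\p_ju)\p_ju .
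\end{equation}
The matrix $\mathcal W$ is symmetric and quadratic in $\nabla u$, and it vanishes where $\eta=0$. So $|\mathcal W|\les|\nabla u||\eta|$. The fields $c\cdot\nabla u$, $c\in\R^2$, solve \eqref{lin}.

Place the origin at $\lim_{t\to T}a(t)$, and set
\[
\|\xi\|_s^2=\int|\xi|^2(1+|z|^2/s)^{-1/2}.
\]
Let $\phi(t)$ be the tangent field with coordinate $\chi(r/\sqrt s)/(z-a)$, and let $\hat\phi=\phi/\|\phi\|_{L^2}$. This is the direction in which $p$ varies. Complex scalars act through $J$, and $(\cdot,\cdot)$ denotes the unweighted Hermitian $L^2$ product.

A \emph{step} is a time interval on which $s$ decreases from $s_0$ to $s_1$, with $\theta^4\le s_1/s_0\le\theta^2$. The small constant $\theta$ is chosen below. Put $\e=s_0^{1/8}$, and rescale so that $s_0=1$. Then $|a|+\la\to0$ and $L:=\log(1/\la)\to\infty$, while $\e L\to0$. With constants depending on $\theta$, tameness gives
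\begin{equation}\label{stepb}
\begin{gathered}
|\dot a|+|\dot p|\les\la,\qquad|\nabla u|\les\frac\la{(r+\la)^2}+\e,\qquad|\eta|\les\e,\\
|\eta|+(r+\la)|u_t|\les\la\log(2+r/\la)+\e r\quad(r\le1).
\end{gathered}
\end{equation}
In particular $\mathcal W$ is \emph{bounded}:
\[
|\mathcal W|\les\frac\la{r+\la}+\e .
\]
The adjoint of $\D$ is $-\Db$. So on a step, a solution of \eqref{lin} with an added forcing term $\D f_1+f_0$ satisfies
\begin{equation}\label{energy}
\sup_t\|\xi\|_1^2+\int\|\Db\xi\|_1^2\,dt\les\|\xi(\text{start})\|_1^2+\int\big(\|f_0\|_1^2+\|f_1\|_1^2\big)\,dt .
\end{equation}

By \eqref{tamecore}, $\phi$ is Lipschitz, $|\phi|\les r(r+\la)^{-2}$, and $\|\phi\|_{L^2}^2\approx L$. By \eqref{chart},
\[
|\Db\phi|\les1+\frac{|\eta|}{r+\la},\qquad|D_t\phi|\les1+\frac{|\dot a|}{(r+\la)^2}+\frac{|u_t|}{r+\la}.
\]
Hence, by \eqref{stepb},
\begin{equation}\label{phi}
\|\Db\phi\|_{L^2}+\|D_t\phi\|_{L^2}+\|\mathcal W\phi\|_{L^2}+|(\p_ju,\phi)|\les1 .
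\end{equation}
After division by $\|\phi\|_{L^2}\approx\sqrt L$, all these errors are $o(1)$.

The next lemma says that a nearly holomorphic field can concentrate only along $\nabla u$ and $\hat\phi$.

\begin{lemma}\label{conc}
Consider a sequence of rescaled steps with $\e\to0$, and one time in each. Let $\xi$ be tangent fields at these times, with $\xi$ and $\Db\xi$ bounded in $L^2(B_1)$. Along a subsequence there are bounded $c\in\R^2$ and $\beta\in\C$ such that
\[
\lim_{\rho\to0}\ \limsup\ \|\xi-c\cdot\nabla u-\beta\hat\phi\|_{L^2(B_\rho)}=0 .
\]
\end{lemma}

\begin{proof}
The fields $\la\xi(a+\la z)$ are bounded in $L^2$, and their $\Db$-derivatives are $O(\la)$ in $L^2$. By elliptic estimates, a subsequence converges in $L^2_{loc}$ to a square-integrable holomorphic field along the limiting bubble. Its coordinate is holomorphic off $0$, has at most a double pole at $0$, and is square integrable near infinity. So it is a multiple of $z^{-2}$, which is a translation of the bubble. This defines $c$. For each fixed $R$, both $\xi-c\cdot\nabla u$ and $\hat\phi$ then tend to zero in $L^2(r\le R\la)$.

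On the annulus $R_0\la<r<\frac12$, where $|w|\le1$, \eqref{chart} shows that $\xi_{\bar z}$ is bounded in $L^2$. Its Cauchy transform is bounded in $L^4(B_1)$. What remains of $\xi$ is holomorphic and bounded in $L^2$, and its Laurent terms are orthogonal. The nonnegative powers are uniformly bounded for $r\le\frac14$. The term in $(z-a)^{-1}$ equals $\beta\hat\phi$ for $r\le\sqrt s/2$, with $\beta$ bounded. The remaining negative powers have norm $O(R_0/R)$ in $L^2(r\ge R\la)$. By \eqref{stepb}, $\|\nabla u\|_{L^2(R\la<r<\rho)}\les1/R+o(1)$. Let $R\to\infty$ and $\rho\to0$.
\end{proof}

\begin{proposition}\label{onestep}
There is $\theta>0$ such that for every $\kappa>0$ there is $s_*>0$ with the following property. Let $\xi$ solve \eqref{lin} on a step with $s_0\le s_*$. Suppose that initially $\xi=\alpha\hat\phi+\xi'$, with $(\xi',\hat\phi)=0$. Then at the end of the step
\[
\xi=c\cdot\nabla u+\tilde\alpha\hat\phi+\tilde\xi',\qquad(\tilde\xi',\hat\phi)=0,
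\]
where
\[
|c|\les|\alpha|+\|\xi'\|_{s_0},\qquad|\tilde\alpha-\alpha|\le\kappa(|\alpha|+\|\xi'\|_{s_0}),\qquad\|\tilde\xi'\|_{s_1}\le\tfrac12\|\xi'\|_{s_0}+\kappa|\alpha| .
\]
\end{proposition}

\begin{proof}
Rescale as above. By \eqref{energy} and \eqref{phi}, the solution starting from $\alpha\hat\phi$ stays within $o(|\alpha|)$ of $\alpha\hat\phi(t)$. So we may assume $\alpha=0$ and $\|\xi'\|_1=1$. We have
\[
\frac d{dt}(\xi,\phi)=-(\Db\xi,\Db\phi)+(\xi,\mathcal W\phi+D_t\phi).
\]
By \eqref{energy} and \eqref{phi} again, $(\xi,\hat\phi)=o(1)$ throughout the step. We claim that at the end of the step, for some bounded $c$ and $\beta$,
\begin{equation}\label{claim}
\|\xi-c\cdot\nabla u-\beta\hat\phi\|_{s_1}\le C_0\sqrt\theta+o(1),
\end{equation}
with $C_0$ independent of $\theta$. Pairing with $\hat\phi$ then gives $|\beta|\le C_0'\sqrt\theta+o(1)$, and the proposition follows for $\theta$ small.

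It suffices to prove \eqref{claim} along a subsequence of any sequence of steps with $\e\to0$. Away from the origin, $\nabla u\to0$. So a subsequence of the $\xi$ converges there, locally uniformly after the initial time, to a solution $\xi_\infty$ of the heat equation with values in a fixed tangent plane. By \eqref{energy}, $\xi_\infty\in L^\infty_tL^2_{loc}$ and $\p_{\bar z}\xi_\infty\in L^2_tL^2_{loc}$, up to the origin. Testing with logarithmic cut-offs, whose gradients tend to zero in $L^2$, shows that $\p_t\xi_\infty=4\p_z\p_{\bar z}\xi_\infty$ across the origin. Thus $\xi_\infty$ is the free heat evolution of a datum with $\|\cdot\|_1\le1$. The weight in $\|\cdot\|_{s_1}^2$ is at most $\theta/|z|$. Hence $\|\xi_\infty\|_{s_1}\le C\sqrt\theta$ on the second half of the step, with an absolute constant $C$.

For $|z|\ge1$ we have $\mathcal W=o(1)$. The energy estimate with a cut-off at radius $R$ therefore bounds the contribution of $|z|\ge2R$ to $\|\xi\|_{s_1}^2$ by $C\theta+C_\theta R^{-2}$, with $C$ absolute.

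Choose $\kappa'=\kappa'(\theta)>0$ so small that, by the energy estimate, the norm $\|\cdot\|_{s_1}$ of a solution at most doubles in time $\kappa'$. By \eqref{energy}, there is a time $t'$ within $\kappa'$ of the end of the step at which $\Db\xi$ is bounded in $L^2(B_1)$. Apply Lemma \ref{conc} at $t'$. Outside any $B_\rho$, both $\hat\phi$ and $\nabla u$ tend to zero in $\|\cdot\|_{s_1}$; for $\nabla u$ we use \eqref{stepb} and the bound on the energy. Combining the three regions gives \eqref{claim} at time $t'$. Finally, $c\cdot\nabla u$ is an exact solution, and $\beta\hat\phi$ is a solution up to $o(1)$. So \eqref{claim} persists to the end of the step, with $C_0$ doubled.
\end{proof}

The unstable directions can be reached from time zero.

\begin{lemma}\label{dense}
Let $t_*<T$. The values at time $t_*$ of solutions of \eqref{lin} with smooth, compactly supported data at time $0$ are dense among the $L^2$ tangent fields.
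\end{lemma}

\begin{proof}
Let $\psi(t_*)$ be orthogonal to all of them, and solve the adjoint equation backward from it. Then $\psi(0)=0$. As an $\R^3$-valued function, $\psi$ satisfies $|\psi_t+\Delta\psi|\les|\psi|+|\nabla\psi|$ on $[0,t_*]$. The backward uniqueness theorem of Lions and Malgrange \cite{LM} gives $\psi\equiv0$.
\end{proof}

\subsection{Winding argument}

\begin{proposition}\label{nointerior}
$\mathcal F_{n,N}$ has empty interior in $\X$.
\end{proposition}

\begin{proof}
Suppose that $u_0$ is an interior point. We will choose a small $\kappa_0$, then a much smaller $\kappa$, and then $s_*$ from Proposition \ref{onestep}. Let $t_*=T(u_0)-s_*/2$.

By Lemma \ref{dense}, there are tangent fields $\xi_1,\xi_2\in C_c^\infty$ whose linearized evolutions at time $t_*$ are as close as we like to $\hat\phi$ and $J\hat\phi$. Let $u^\sigma$ be the solution with datum $\pi(u_0+\sigma_1\xi_1+\sigma_2\xi_2)$, $\sigma\in\R^2$. For $|\sigma|<\sigma_0$ it is tame, and by Lemma \ref{closed} its lifespan $T(\sigma)$ is continuous. Decrease $\sigma_0$ if necessary. Then for every such $\sigma$ and every unit vector $\dot\sigma$, the field $\xi=\dot\sigma\cdot\p_\sigma u^\sigma$ satisfies, at time $t_*$,
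\[
\xi=\alpha_0\hat\phi+\xi_0',\qquad(\xi_0',\hat\phi)=0,\qquad\tfrac12\le|\alpha_0|\le2,\qquad\|\xi'_0\|_{L^2}\le\kappa_0|\alpha_0| .
\]

Take $t_1<T(0)$ very close to $T(0)$, and let $a_1$ and $\la_1$ be the parameters of $u^0(t_1)$. Below, $o(1)$ refers to $\la_1\to0$. Consider the open set
\[
\Omega=\big\{|\sigma|<\sigma_0:\ T(\sigma)>t_1,\ \ |a^\sigma(t_1)-a_1|<\la_1^{0.95},\ \ \tfrac14\la_1<\la^\sigma(t_1)<4\la_1\big\}.
\]
For $\sigma\in\Omega$, tameness gives
\begin{equation}\label{life}
\la_1/(4n)\le T(\sigma)-t_1\le(4\la_1)^{1/n}.
\end{equation}

\emph{Step 1: propagation of the cone.} Let $\sigma\in\Omega$. By \eqref{life}, we can divide $[t_*,t_1]$ into $k\les\log(1/\la_1)$ steps for $u^\sigma$. Apply Proposition \ref{onestep} on each, carrying along the exact solutions $c\cdot\nabla u$. After $i$ steps,
\[
\xi=c_i\cdot\nabla u+\alpha_i\hat\phi+\xi_i',\qquad\|\xi_i'\|_s\le\kappa_0|\alpha_i|,
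\]
with $|\alpha_{i+1}-\alpha_i|\le2\kappa|\alpha_i|$ and $|c_{i+1}-c_i|\les|\alpha_i|$. If $\kappa$ is small enough, then for all $i\le k$,
\begin{equation}\label{sizes}
\la_1^{0.005}\le|\alpha_i|\le\la_1^{-0.005},\qquad|c_i|\le\la_1^{-0.01}.
\end{equation}
We have $(\p_t-\Delta)|\xi|\le|\nabla u|^2|\xi|$. Use the mean value inequality at scale $\la_1$, together with \eqref{energy} on the last step. It gives $|\xi(a^\sigma,t_1)|\les\la_1^{-1.01}$. Differentiating $u^\sigma(a^\sigma,t_1)=-N$, we obtain
\begin{equation}\label{da}
|\p_\sigma a^\sigma(t_1)|\les\la_1^{-0.01}.
\end{equation}

\emph{Step 2: measuring $p$.} Let $\mathcal A=\{\la_1^{0.9}<|z-a_1|<\la_1^{0.8}\}$ and $L_1=0.1\log(1/\la_1)$. Define the smooth map $\Phi:\Omega\to\C$ by
\[
\Phi(\sigma)=\frac1{2\pi L_1}\int_{\mathcal A}\frac{w^\sigma(z,t_1)}{\bar z-\bar a_1}\,dxdy .
\]
This is an average of the integrals $\frac1{2\pi i}\oint w^\sigma dz$ over circles in $\mathcal A$. Use Stokes' theorem to move each circle to $r=R_0\la$. The boundedness of $\eta$ and \eqref{tamecore} give
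\begin{equation}\label{Phip}
\Phi(\sigma)=p^\sigma(t_1)+o(\la_1).
\end{equation}

The derivative $d\Phi(\dot\sigma)$ is the same integral, with $w^\sigma$ replaced by the coordinate of $\xi$. On $\mathcal A$ we have $r\ll\sqrt s$, and the three parts of $\xi$ contribute as follows.
\begin{itemize}
\item The part $\alpha_k\hat\phi$ gives $(1+o(1))\alpha_k/\|\phi\|_{L^2}$, of modulus $\gtrsim|\alpha_k|/\sqrt{L_1}$.
\item By the Cauchy--Schwarz inequality, $\xi_k'$ gives $O(\kappa_0|\alpha_k|/\sqrt{L_1})$.
\item By the gradient bound (3), $c_k\cdot\nabla u$ gives $O(\la_1^{0.1}|c_k|)$.
\end{itemize}
We fix $\kappa_0$ so that the first contribution dominates the second. By \eqref{sizes},
\begin{equation}\label{dPhi}
|d\Phi(\dot\sigma)|\ge\la_1^{0.01}|\dot\sigma|\qquad\text{on }\Omega .
\end{equation}

\emph{Step 3: turning the bubble.} By \eqref{dPhi}, $\Phi$ is a local diffeomorphism. Starting from $\sigma(0)=0$, lift the circular path
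\[
\Phi(\sigma(\vartheta))=e^{i\vartheta}\Phi(0),\qquad0\le\vartheta\le\vartheta_1:=\log^2(1/\la_1).
\]
For as long as the lift exists, $|\sigma'(\vartheta)|\le2\la_1^{0.99}$. By \eqref{da} and \eqref{Phip}, it satisfies
\[
|\sigma|\le\la_1^{0.97},\qquad|a^\sigma(t_1)-a_1|\le\la_1^{0.97},\qquad\tfrac12\la_1\le\la^\sigma(t_1)\le2\la_1 .
\]
Together with \eqref{life} and the continuity of $T$, this keeps it in a compact subset of $\Omega$. So the lift exists on all of $[0,\vartheta_1]$.

The function $(\vartheta,t)\mapsto p^{\sigma(\vartheta)}(t)$ is continuous and does not vanish on the rectangle $[0,\vartheta_1]\times[t_*,t_1]$. The total change of its argument around the boundary is therefore zero. We estimate the change along each side.
\begin{itemize}
\item On the side $t=t_1$ it is $\vartheta_1+o(1)$, by \eqref{Phip}.
\item On the side $t=t_*$ it is $o(1)$, because $\sigma(\vartheta)\to0$ uniformly.
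\item On each of the other two sides, by condition (1) and \eqref{life}, it is at most
\[
\int_{t_*}^{t_1}\frac{n\,dt}{T(\sigma)-t}\les\log(1/\la_1).
\]
\end{itemize}
Hence $\log^2(1/\la_1)\les\log(1/\la_1)$. This is false when $t_1$ is close enough to $T(0)$.
\end{proof}

\subsection{Completion of the proof}

By Lemma \ref{closed} and Proposition \ref{nointerior}, each $\mathcal F_{n,N}$ is nowhere dense. Every datum with a simple blow-up lies in one of these countably many sets, or in the image of one under a fixed reflection. This proves Theorem \ref{meagre}.

Now let $u_0\in\X_1$, and suppose that $T=T(u_0)<\infty$. We use the bubbling theorem \cite{Q,DT}; see \cite{JLS} for the domain $\R^2$. It states that, along a sequence of times tending to $T$, the solution is the sum of $u(T)$, finitely many rescaled nonconstant harmonic maps at separated scales or positions, and an error tending to zero in $\dot H^1$. Both the energy and the integral of $\Jac$ are additive in this decomposition. If the bubbles have degrees $d_1,\dots,d_k$, with $k\ge1$, then
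\[
\sum_i|d_i|+\Big|1-\sum_id_i\Big|\le\frac{\E(u_0)}{4\pi}<3 .
\]
The left side is an odd integer, so it equals $1$. Hence $k=1$ and $d_1=1$, and the blow-up is simple.

By Theorem \ref{meagre}, the set $\{u_0\in\X_1:T(u_0)\le T_0\}$ is meagre. It is closed in $\X_1$, since $T$ is lower semicontinuous. By Baire's theorem, its complement is open and dense in $\X_1$, and the intersection of these complements over $T_0\in\mathbb N$ is a dense $G_\delta$. This proves Theorem \ref{main}. \qed

\begin{thebibliography}{RWW}

\bibitem[BHK]{BHK} J. B. van den Berg, J. Hulshof and J. R. King, \emph{Formal asymptotics of bubbling in the harmonic map heat flow}, SIAM J. Appl. Math. 63 (2003).

\bibitem[BW]{BW} J. B. van den Berg and J. F. Williams, \emph{(In-)stability of singular equivariant solutions to the Landau--Lifshitz--Gilbert equation}, European J. Appl. Math. 24 (2013).

\bibitem[CDY]{CDY} K.-C. Chang, W.-Y. Ding and R. Ye, \emph{Finite-time blow-up of the heat flow of harmonic maps from surfaces}, J. Differential Geom. 36 (1992).

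\bibitem[DPW]{DPW} J. D\'avila, M. del Pino and J. Wei, \emph{Singularity formation for the two-dimensional harmonic map flow into $S^2$}, Invent. Math. 219 (2020).

\bibitem[DT]{DT} W. Ding and G. Tian, \emph{Energy identity for a class of approximate harmonic maps from surfaces}, Comm. Anal. Geom. 3 (1995).

\bibitem[ES]{ES} J. Eells and J. H. Sampson, \emph{Harmonic mappings of Riemannian manifolds}, Amer. J. Math. 86 (1964).

\bibitem[GNT]{GNT} S. Gustafson, K. Nakanishi and T.-P. Tsai, \emph{Asymptotic stability, concentration, and oscillation in harmonic map heat-flow, Landau--Lifshitz, and Schr\"odinger maps on $\R^2$}, Comm. Math. Phys. 300 (2010).

\bibitem[GR]{GR} S. Gustafson and D. Roxanas, \emph{Global solutions for the critical, higher-degree corotational harmonic map heat flow to $\Sp$}, arXiv preprint (2017).

\bibitem[HLS]{HLS} Y. He, Z. Li and C. Song, \emph{Refined analysis on finite-time singularities of almost-holomorphic harmonic map flow}, arXiv:2610.34132.

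\bibitem[JL]{JL} J. Jendrej and A. Lawrie, \emph{Bubble decomposition for the harmonic map heat flow in the equivariant case}, Calc. Var. Partial Differential Equations 62 (2023).

\bibitem[JLS]{JLS} J. Jendrej, A. Lawrie and W. Schlag, \emph{Continuous in time bubble decomposition for the harmonic map heat flow}, Forum Math. Pi 13 (2025).

\bibitem[JK]{JK} U. Jeong and T. Kim, \emph{Classification for the $2$-equivariant harmonic map heat flow and the radial energy-critical nonlinear heat equation in dimension $6$}, arXiv:2609.27683.

\bibitem[KM]{KM} K. Kim and F. Merle, \emph{On classification of global dynamics for energy-critical equivariant harmonic map heat flows and radial nonlinear heat equation}, arXiv:2404.04247.

\bibitem[K]{K} T. Kim, \emph{No bubble trees for the $1$-equivariant harmonic map heat flow and the radial energy-critical nonlinear heat equation in low dimensions}, arXiv:2608.22447.

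\bibitem[Li]{Li} G. M. Lieberman, \emph{Second Order Parabolic Differential Equations}, World Scientific, 1996.

\bibitem[LW]{LW} F. Lin and C. Wang, \emph{The Analysis of Harmonic Maps and Their Heat Flows}, World Scientific, 2008.

\bibitem[LM]{LM} J.-L. Lions and B. Malgrange, \emph{Sur l'unicit\'e r\'etrograde dans les probl\`emes mixtes paraboliques}, Math. Scand. 8 (1960).

\bibitem[MRR]{MRR} F. Merle, P. Rapha\"el and I. Rodnianski, \emph{Blowup dynamics for smooth data equivariant solutions to the critical Schr\"odinger map problem}, Invent. Math. 193 (2013).

\bibitem[Q]{Q} J. Qing, \emph{On singularities of the heat flow for harmonic maps from surfaces into spheres}, Comm. Anal. Geom. 3 (1995).

\bibitem[RS1]{RSa} P. Rapha\"el and R. Schweyer, \emph{Stable blowup dynamics for the $1$-corotational energy critical harmonic heat flow}, Comm. Pure Appl. Math. 66 (2013).

\bibitem[RS2]{RSb} P. Rapha\"el and R. Schweyer, \emph{Quantized slow blow-up dynamics for the corotational energy-critical harmonic heat flow}, Anal. PDE 7 (2014).

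\bibitem[RWW]{RWW} M. Rupflin, A. Waldron and S. Woodward, \emph{Topping's conjecture for solutions of harmonic map flow with isolated bubbles}, arXiv:2610.13746.

\bibitem[SW]{SW} C. Song and A. Waldron, \emph{Harmonic map flow for almost-holomorphic maps}, arXiv preprint (2020).

\bibitem[St]{St} M. Struwe, \emph{On the evolution of harmonic mappings of Riemannian surfaces}, Comment. Math. Helv. 60 (1985).

\bibitem[T]{T} P. Topping, \emph{Repulsion and quantization in almost-harmonic maps, and asymptotics of the harmonic map flow}, Ann. of Math. 159 (2004).

\end{thebibliography}

\end{document}
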